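# Quantization commutes with reduction for the discrete series, without properness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H\subset G$ be connected linear real reductive groups. We compute the multiplicity of every discrete series of $H$ in every discrete series of $G$. It equals the quantization of the symplectic quotient of the two coadjoint orbits, and it is given by an explicit formula of Blattner type. The moment map need not be proper, the restriction need not be discretely decomposable, and the quotient may be singular or noncompact. The same theorem gives the multiplicities of the discrete series of $G$ in $L^2(H\backslash G)$ whenever the complexified space is tempered.

## 1. Introduction

Braverman's index [Br] is a basic tool for extending the principle that quantization commutes with reduction [GS] to noncompact manifolds. The model problem for that principle is Kirillov's. Let $\mathbf H\subset\mathbf G$ be connected reductive algebraic groups over $\mathbb R$, and let $H\subset G$ be the identity components of their real points. Let $\pi,\sigma$ be discrete series of $G,H$, with coadjoint orbits $\Omega_\pi,\Omega_\sigma$. Write $\mathrm{pr}$ for restriction of linear forms from $\operatorname{Lie}G$ to $\operatorname{Lie}H$. Is the multiplicity of $\sigma$ in $\pi|_H$ the quantization of
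$$M(\pi,\sigma)=\big(\Omega_\pi\cap \mathrm{pr}^{-1}\Omega_\sigma\big)/H\ ?$$

### What was known

For $H$ maximal compact, the multiplicities are given by Blattner's formula [HS], and Paradan [P1] expressed them through reduced spaces. The best general result is Paradan's theorem [P2]: the answer is yes if $\mathrm{pr}$ is *proper* on $\Omega_\pi$. By Duflo–Vargas [DV], properness is equivalent to admissibility in Kobayashi's sense [Kb], meaning that $\pi|_H$ is a discrete sum with finite multiplicities. This already fails for a holomorphic times an antiholomorphic discrete series of $SL_2(\mathbb R)$.

The general noncompact theorems compute an index, either for compact groups with proper moment map [MZ] or under cocompactness hypotheses [MaZ, HM]. For nonadmissible restrictions there are sufficient conditions for occurrence [HaL, ØV], complete answers for special pairs such as $U(p,q)\supset U(p-1,q)$ [He, BP], and asymptotic results on Plancherel supports [HO]. I know of no earlier general multiplicity formula.

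### Results

Dimensions are taken in $\mathbb N\cup\{\infty\}$.

**Theorem 1.** *For all $\pi$ and $\sigma$, the space $M=M(\pi,\sigma)$ has the structure of a normal complex variety, projective over an affine variety. For the half-form corrected prequantum sheaf $\mathcal L_M$ defined below,*
$$\dim\operatorname{Hom}_H(\sigma,\pi|_H)=\dim H^0(M,\mathcal L_M),\qquad H^i(M,\mathcal L_M)=0\quad(i>0).$$

We prove a more general statement. Gothic letters denote complexified Lie algebras, and a subscript $0$ denotes real forms. Choose a Cartan involution preserving $H$, with maximal compact subgroups $K$ and $K_H=H\cap K$. Identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form $B$, positive on $\mathfrak p_0$ and negative on $\mathfrak k_0$. We have orthogonal decompositions
$$\mathfrak g=\mathfrak k\oplus\mathfrak p,\qquad \mathfrak h=\mathfrak k_H\oplus\mathfrak s,\qquad \mathfrak p=\mathfrak s\oplus\mathfrak q .$$

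For $\gamma\in\mathfrak h$ semisimple with real eigenvalues, let $|V|_\gamma$ be the sum of the absolute values of its eigenvalues on $V$. We assume
$$|\mathfrak g|_\gamma\ \ge\ 2\,|\mathfrak h|_\gamma\quad\text{for all such }\gamma. \tag{T}$$
This is the Benoist–Kobayashi criterion for temperedness of the complexified homogeneous space [BK].

Let $T\subset K$ be a compact Cartan subgroup and $\Lambda$ the Harish-Chandra parameter of $\pi$, so that $\Omega_\pi=G\cdot(-i\Lambda)$. The roots positive on $\Lambda$ split into compact and noncompact ones, $\Delta_c^+$ and $\Delta_n^+$. Their half sums are $\rho_c,\rho_n$, and $\rho=\rho_c+\rho_n$.

Let $\mathfrak n$ be the sum of the *negative* root spaces. Let $\mathcal B$ be the flag variety, with base point $\mathfrak t+\mathfrak n$, and let $\mathfrak n_x$ be the nilradical at $x\in\mathcal B$. Let $\mathcal O(\nu)$ be the line bundle of weight $\nu$ at the base point. Put $Q=K/T\subset\mathcal B$ and
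$$\mathcal Y=T_Q^*\mathcal B=\{(x,\zeta):x\in Q,\ \zeta\in\mathfrak n_x\cap\mathfrak p\},\qquad Z=\{(x,\zeta)\in\mathcal Y:\zeta\perp\mathfrak s\}.$$

Let $Z^{ss}$ be the semistable locus for the complexification $\mathbf K_H$ of $K_H$ and the ample bundle $\mathcal O(2\Lambda)$. Let $\mathcal L$ be the pullback of $\mathcal O(\Lambda+\rho_n-\rho_c)$ to $\mathcal Y$, and let $\mathcal L_M$ be its sheaf of invariant sections on $Z^{ss}/\!/\mathbf K_H$. Finally, let $\Pi$ be the Harish-Chandra module of $\pi$, and put
$$m(\pi)=\dim\operatorname{Hom}_G(\pi,L^2(H\backslash G)).$$

**Theorem 2.** *Assume* (T).

**(a)** *The symplectic quotient $M=(\Omega_\pi\cap\mathfrak h_0^\perp)/H$ is homeomorphic to $Z^{ss}/\!/\mathbf K_H$. The homeomorphism respects orbit type strata, their symplectic forms, and the line bundles attached to characters of $T$.*

**(b)** *We have $m(\pi)=\dim H^0(M,\mathcal L_M)$, and $H^i(M,\mathcal L_M)=0$ for $i>0$.*

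**(c)** *Define a power series in $q$, with characters of $K$ as coefficients, by*
$$\Theta_q=\sum_{w\in W_K}w\left(\frac{e^{\Lambda+\rho_n-\rho_c}}{\prod_{\alpha\in\Delta_c^+}(1-e^{-\alpha})\prod_{\beta\in\Delta_n^+}(1-qe^{\beta})}\right).$$
*Define $m_n$ by*
$$\sum_{n\ge0}m_nq^n=\int_{K_H}\Theta_q(l)\,\det\nolimits_{\mathfrak s}(1-q\operatorname{Ad}l)\,dl .\tag{1}$$
*Then every $m_n$ is nonnegative, and $m(\pi)=\sum_n m_n$.*

**(d)** *We have $H_j(\mathfrak h,K_H;\Pi)=0$ for $j>0$. The period form*
$$P(u,v)=\int_H\langle hu,v\rangle\,dh$$
*is positive definite on $\Pi/\mathfrak h\Pi$, and the completion is conjugate-isomorphic to $\operatorname{Hom}_G(\pi,L^2(H\backslash G))$. In particular, if $m(\pi)<\infty$, every $\mathfrak h$-invariant linear form on $\Pi$ comes from a $G$-map $\pi\to L^2(H\backslash G)$.*

Theorem 1 follows by applying Theorem 2 to the diagonal $H\subset G\times H$ and the representation $\pi\boxtimes\bar\sigma$. Condition (T) then says $|\mathfrak g|_\gamma\ge|\mathfrak h|_\gamma$, which always holds. The homogeneous space is $G$, and the $\pi$-isotypic part of $L^2(G)$ is $\pi\otimes\bar\pi$. So the multiplicity is $\dim\operatorname{Hom}_H(\sigma,\pi)$, and the reduced space is $M(\pi,\sigma)$.

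**Corollary 3.** *In the setting of either theorem:*

1. *If the multiplicity is nonzero, then $M\neq\emptyset$.*
2. *If $M$ is compact, the multiplicity is finite. Each noncompact component of $M$ contributes $0$ or $\infty$.*
3. *If $M$ is compact and $H$ acts freely on the level set, the multiplicity is $\int_M e^{\omega_M/2\pi}\hat A(M)$.*

**Examples.** For $SL_2(\mathbb R)$, take $\pi=D_a^+\boxtimes D_b^-$ and $\sigma=D_c^+$. Then (1) is the constant term in $z$ of $z^{a-b-c}/(1-qz^{-2})$. So $D_c^+$ occurs once if $a-b-c\in\{0,2,4,\dots\}$, and otherwise does not occur. This is the classical answer.

For $U(p,q)\supset U(p-1,q)$, the entries of the two Harish-Chandra parameters lie in different cosets of $\mathbb Z$. A point of $\Omega_\pi$ over a diagonal element of $\Omega_\sigma$ is a bordered diagonal matrix. Its characteristic polynomial determines the corner entry and the moduli of the border entries, and these moduli are nonzero. So $M$ is empty or is a point with trivial stabilizer. Hence $\sigma$ occurs, once, exactly when $\Omega_\sigma\subset\mathrm{pr}\,\Omega_\pi$. This is the orbit form of the branching law in [He].

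The results concern the discrete spectrum. I do not treat the continuous spectrum or nonlinear groups.

### Method

Formula (1) has the shape of Braverman's index of the total space of a vector bundle, tamed by rotation of the fibres [Br, §6]. The circle rotating the fibres of $\mathcal Y$ supplies the finiteness that properness used to supply.

Section 3 computes $\Pi/\mathfrak h\Pi$ using Teleman's theorem. The main difficulty is to show that all of this algebraic space is seen in $L^2$. In Section 6 we move a hypothetical null vector of $P$ to large parameters by an $H$-invariant differential operator. There we detect it by a local solution with exponential bounds, and globalize that solution by a weighted $\bar\partial$-estimate.

The estimate follows Andreotti–Vesentini and Hörmander [AV, Hö]. Translation of symmetry breaking operators appears, for general linear and unitary groups, in [KS]. The Moser argument in Section 7 is modelled on those of McDuff and Deltour in the Kähler case [Mc, De].

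## 2. The geometric realization

Put $\lambda=\Lambda-\rho$, a dominant integral weight. Let $s=\dim Q$ and $r=\operatorname{codim}Q$. Let $\mathcal N$ be the normal bundle of $Q$, and let $D=G/T\subset\mathcal B$ be the open orbit containing $Q$. We use the realization of the discrete series as algebraic local cohomology [HMSW]:
$$\Pi=H^r_Q(\mathcal B,\mathcal O(\lambda)).$$

Take local coordinates $(y,w)$ with $Q=\{w=0\}$, and trivialize the line bundle. An element $v\in\Pi$ is represented by a unique finite sum
$$v=\sum_{\beta\in\mathbb N^r} v_\beta(y)\,w^{-\beta}/(w_1\cdots w_r).$$
Let $F_n\Pi$ be the subspace where only $|\beta|\le n$ occurs. Write $\oint$ for $(2\pi i)^{-r}$ times the integral over a small torus around $w=0$. For $v\in F_n\Pi$,
$$\hat v(y,\zeta)=\oint e^{\zeta\cdot w}v\,dw$$
is a polynomial of degree at most $n$ in $\zeta$. Its part of degree $n$ is an intrinsically defined section $\operatorname{gr}_nv$ of $\mathcal O(\lambda)\otimes\det\mathcal N=\mathcal L$ on $\mathcal Y$. For $X\in\mathfrak g$ we have $\operatorname{gr}_{n+1}(Xv)=B(\zeta,X)\operatorname{gr}_nv$.

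The canonical bundle of $\mathcal Y$ is $\mathcal K_{\mathcal Y}=\mathcal O(2\rho_n-2\rho_c)$. Therefore
$$\mathcal L^2=\mathcal O(2\Lambda)\otimes\mathcal K_{\mathcal Y},\qquad \mathcal L=\mathcal O(\lambda+2\rho_c)\otimes\mathcal K_{\mathcal Y}.\tag{2}$$
The map $\mathcal Y\to\mathfrak p$ is projective, and $\mathcal O(\lambda+2\rho_c)$ is ample on $Q$. Relative Kodaira vanishing gives $H^i(\mathcal Y,\mathcal L)=0$ for $i>0$. Hence
$$\operatorname{gr}\Pi=H^0(\mathcal Y,\mathcal L)=\bigoplus_nH^0(Q,\mathcal L\otimes S^n\mathcal N).\tag{3}$$

By Borel–Weil–Bott, the graded character of (3) is $\Theta_q$. The space $F_0\Pi$ is irreducible of highest weight $\Lambda+\rho_n-\rho_c$. Every other $K$-type has highest weight obtained from this one by adding positive noncompact roots.

We also need the usual pairing with Dolbeault forms. For any neighbourhood $U$ of $Q$ there is a natural map $\Pi\to H^r_c(U,\mathcal O(\lambda))$, compatible with holomorphic differential operators. Thus $v\in\Pi$ is represented by a smooth $\bar\partial$-closed $(0,r)$-form $\tilde v$ with compact support in $U$. Let $\alpha$ be a locally $L^2$, $\bar\partial$-closed $(0,s)$-form near $Q$, with values in $\mathcal O(-\Lambda-\rho)=\mathcal O(-\lambda)\otimes\mathcal K_{\mathcal B}$. Put
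$$(\alpha,v)=\int\alpha\wedge\tilde v .$$
For $v\in F_0\Pi$ and smooth $\alpha$, this is the integral of $\alpha v$ over $Q$, up to a fixed nonzero constant. A vector field $V$ that is the conjugate of a holomorphic one acts on the Dolbeault complex by $\bar\partial\iota_V+\iota_V\bar\partial$. So the class of a small translate $g\tilde v$, for $g\in\mathbf G(\mathbb C)$, depends holomorphically on $g$.

## 3. The coinvariants

Let $\mu:\mathcal Y\to\mathfrak s^*$ be the map $\mu(x,\zeta)=B(\zeta,\cdot)$, so that $Z=\mu^{-1}(0)$. Embed $\mathcal B$ in $\mathbb P(V)$ by $\mathcal O(2\Lambda)$, and let $v_x\in V$ be a nonzero vector over $x$. Then $(x,\zeta)$ is semistable exactly when the closure of $\mathbf K_H\cdot(v_x,\zeta)$ does not meet $0\times\mathfrak g$.

**Lemma 4.** *The map $\mu$ is a submersion on $\mathcal Y^{ss}$. In particular $Z^{ss}$ is smooth.*

*Proof.* The differential of $\mathcal Y\to\mathfrak p$ at $(x,\zeta)$ has image $[\mathfrak k,\zeta]+(\mathfrak n_x\cap\mathfrak p)$. Suppose a nonzero $e\in\mathfrak s$ is orthogonal to this image. Then $[e,\zeta]=0$. Also $e\in\mathfrak n_x$, because $\mathfrak n_x\cap\mathfrak p$ is its own orthogonal in $\mathfrak p$. Thus $e$ is nilpotent and $ev_x=0$.

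By [KR], $e$ is the raising element of an $\mathfrak{sl}_2$-triple in $\mathfrak h$ whose neutral element $\gamma$ lies in $\mathfrak k_H$. Both $v_x$ and $\zeta$ are killed by $e$, so they involve only nonnegative weights of $\gamma$. Hence $t^\gamma(v_x,\zeta)$ has a limit $(v',\zeta')$ as $t\to0$.

The vector $v'$ has weight zero and is killed by $e$, so it is fixed by $\mathfrak{sl}_2$. It lies in the cone over $\mathcal B$, and points of $\mathcal B$ have solvable stabilizers. So $v'=0$, and $(x,\zeta)$ is unstable. ∎

**Lemma 5.** *Let $z\in\mathcal Y^{ss}$. There are a positive multiple $\nu$ of $2\Lambda$, an integer $m\ge0$, and an element*
$$a\in\big(H^0(\mathcal B,\mathcal O(\nu))\otimes S^m\mathfrak g\big)^{\mathbf H}$$
*with $a(z)\ne0$.*

*Proof.* Let $z=(x,\zeta)$. Use Hermitian norms invariant under the compact form $\mathfrak k_0+i\mathfrak p_0$. Take a vector $(v',\zeta')$ of minimal norm in the closure of $\mathbf K_H\cdot(v_x,\zeta)$. Then $v'\ne0$ lies over $Q$, and $\zeta'\in\mathfrak p$.

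For $X\in\mathfrak p$ we have $\langle[X,\zeta'],\zeta'\rangle=0$, since $\mathfrak k\perp\mathfrak p$. We also have $\langle Xv',v'\rangle=0$, since $v'$ is a weight vector for a maximal torus of $K$ and $\mathfrak p$ has no zero weight. So $(v',\zeta')$ is critical for the norm on its whole $\mathbf H(\mathbb C)$-orbit. By Kempf–Ness [KN], that orbit is closed.

The orbit is disjoint from $0\times\mathfrak g$. Hence some $\mathbf H$-invariant polynomial vanishes on $0\times\mathfrak g$ and is nonzero at $(v',\zeta')$, and therefore at $(v_x,\zeta)$. Take a bihomogeneous component that is nonzero at $(v_x,\zeta)$. ∎

**Proposition 6.** *Assume* (T). *For $j>0$ we have $H_j(\mathfrak h,K_H;\Pi)=0$ and $H^j(Z^{ss},\mathcal L)^{K_H}=0$. Restriction of symbols gives an isomorphism*
$$\operatorname{gr}(\Pi/\mathfrak h\Pi)\cong H^0(Z^{ss},\mathcal L)^{K_H},$$
*and the Hilbert series of this space is* (1).

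*Proof.* We recall Teleman's theorem [Te, §2]; see [HL, §§1–2] for smooth varieties projective over an affine variety. Each Kirwan–Ness stratum $S$ of $\mathcal Y\setminus\mathcal Y^{ss}$ comes with a cocharacter $\gamma$ of $\mathbf K_H$ and a connected set $F$ of $\gamma$-fixed points. Orient $\gamma$ so that $\mathcal O(2\Lambda)$ has weight $2\kappa>0$ on $F$. Let $t_+$ and $-t_-$ be the sums of the positive and of the negative weights on $T\mathcal Y|_F$. The determinant of the normal bundle $N_S$ has weight $t_+-\frac12|\mathfrak k_H|_\gamma$.

The theorem says the following. If $\mathcal V$ is an equivariant vector bundle, and all weights of $\mathcal V\otimes\det N_S$ on $F$ are positive for every stratum, then
$$H^*(\mathcal Y,\mathcal V)^{K_H}\cong H^*(\mathcal Y^{ss},\mathcal V)^{K_H}.$$

Take $\mathcal V=\wedge^j\mathfrak s\otimes\mathcal L$. By (2), $\mathcal L$ has weight $\kappa-\frac12(t_+-t_-)$. The weights of $\wedge^j\mathfrak s$ are at least $-\frac12|\mathfrak s|_\gamma$. Up to sign, the weights of $T\mathcal Y$ are those of $T\mathcal B$, so $t_++t_-=\frac12|\mathfrak g|_\gamma$. Every weight of $\mathcal V\otimes\det N_S$ is therefore at least
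$$\kappa+\tfrac14|\mathfrak g|_\gamma-\tfrac12|\mathfrak h|_\gamma>0,$$
by (T). So the theorem applies to each term of the Koszul complex $\wedge^\bullet\mathfrak s\otimes\mathcal L$ of $\mu$.

On $\mathcal Y$ these terms have no higher cohomology. On $\mathcal Y^{ss}$ the complex resolves $\mathcal L|_{Z^{ss}}$, by Lemma 4. Comparing invariant hypercohomology and using (3), we get for all $j\in\mathbb Z$
$$H_j\big((\wedge^\bullet\mathfrak s\otimes\operatorname{gr}\Pi)^{K_H}\big)\cong H^{-j}(Z^{ss},\mathcal L)^{K_H}.$$
The left side vanishes for $j<0$ and the right side for $j>0$. So both vanish unless $j=0$.

The complex on the left is the associated graded of $(\wedge^\bullet\mathfrak s\otimes\Pi)^{K_H}$, filtered by $\wedge^j\mathfrak s\otimes F_{n-j}\Pi$. That complex computes $H_*(\mathfrak h,K_H;\Pi)$, and $H_0=\Pi/\mathfrak h\Pi$ because $K_H$ is connected. The spectral sequence is concentrated in one homological degree, which gives the vanishing and the isomorphism. The Euler characteristic in each graded degree gives (1). ∎

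## 4. Periods

Let $\mathcal H=\operatorname{Hom}_G(\pi,L^2(H\backslash G))$, with its natural Hilbert space structure. Its elements are the same as $(\mathfrak g,K)$-maps $\tau:\Pi\to C^\infty\cap L^2(H\backslash G)$. The functions $\tau v$ are real analytic. The linear form $\ell_\tau(v)=(\tau v)(1)$ is $\mathfrak h$-invariant.

**Lemma 7.** *Assume* (T). *For $u\in\Pi$, the formula $(\tau_uv)(g)=\int_H\langle hgv,u\rangle\,dh$ defines an element $\tau_u\in\mathcal H$. If $d_\pi$ is the formal degree, then*
$$\ell_\tau(u)=d_\pi\langle\tau,\tau_u\rangle\qquad(\tau\in\mathcal H).\tag{4}$$

*Proof.* Let $\Xi$ be Harish-Chandra's spherical function, let $|g|=\operatorname{dist}(K,gK)$, and put $\Xi_N(g)=\Xi(g)(1+|g|)^{-N}$. The $K$-finite matrix coefficients of $\pi$ are $O(\Xi_N)$ for every $N$ [HC].

For $X\in\mathfrak s_0$, the value $\Xi(e^X)$ is at most a polynomial times $e^{-|\mathfrak g|_X/4}$. The Haar density of $H$ in polar coordinates is $O(e^{|\mathfrak h|_X/2})$. So (T) gives $\int_H\Xi_N<\infty$ for large $N$.

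The identity $\int_K\Xi(x\kappa y)\,d\kappa=\Xi(x)\Xi(y)$ and the convergence of $\int_G\Xi\,\Xi_{N_0}$ for some $N_0$ give $\Xi_N*\Xi_N\le C\,\Xi_{N-N_0}$. Hence, for large $N$,
$$\int_{H\backslash G}\Big(\int_H\Xi_N(hg)\,dh\Big)^2dg=\int_H\Xi_N*\Xi_N<\infty .$$
This proves $\tau_u\in\mathcal H$. It also justifies unfolding: for a unit vector $v\in\Pi$,
$$\langle\tau,\tau_u\rangle=\int_G(\tau v)(g)\,\overline{\langle gv,u\rangle}\,dg .$$

Let $E$ be the projection onto the finitely many $K$-types occurring in $u$. Write $\ell_\tau\circ E=\langle\cdot,u'\rangle$ with $u'\in\Pi$. In the last integral we may project $\tau v$ on the left by $E$. This replaces it by $\langle gv,u'\rangle$, since the two analytic functions have the same Taylor series at $1$. Schur orthogonality then gives $d_\pi^{-1}\langle u,u'\rangle=d_\pi^{-1}\ell_\tau(u)$. ∎

By (4), $P(u,v)=d_\pi\langle\tau_v,\tau_u\rangle$ is a positive semidefinite form on $\Pi/\mathfrak h\Pi$. The $\tau_u$ are dense in $\mathcal H$, because $\ell_\tau$ determines $\tau$. Moreover,
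$$P(u,u)=0\iff \ell_\tau(u)=0\ \text{ for all }\tau\in\mathcal H.\tag{5}$$

## 5. A weighted $\bar\partial$-estimate

The $(0,j)$-forms on $D$ with values in $\mathcal O(-\chi)$ are the functions $G\to\wedge^j\mathfrak n^*$ of total weight $\chi$ under right translation by $T$. The operator $\bar\partial$ is the Lie algebra differential of $\mathfrak n$, acting on the right. We regard $H$-invariant forms as functions on $H\backslash G$, and take their $L^2$ norms there.

The holomorphic tangent space $\bar{\mathfrak n}$ is the sum of a *horizontal* part $\bar{\mathfrak n}\cap\mathfrak p$, of dimension $r$, and a *vertical* part $\bar{\mathfrak n}\cap\mathfrak k$, of dimension $s$. The invariant metric on $\mathcal O(-\nu)$ has curvature $R_\nu(V,\bar W)=\nu([V,\bar W])$. For $\nu$ strictly dominant, it is positive definite on the horizontal space and negative definite on the vertical space. The two spaces are $R_\nu$-orthogonal.

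For a function $f$ on $G/K$, pulled back to $D$,
$$\partial\bar\partial f(V,\bar W)=V\bar Wf-[V,\bar W]_{\mathfrak n}f .\tag{6}$$
This form vanishes on the vertical space. For horizontal $V=X+iX'$ with $X,X'\in\mathfrak p_0$, its value at $(V,\bar V)$ is $\operatorname{Hess}f(X,X)+\operatorname{Hess}f(X',X')$. So it is nonnegative on the horizontal space if $f$ is convex.

Let $d$ be the distance in $G/K$ to the totally geodesic submanifold $H/K_H$. It is convex and $H$-invariant. In the Mostow decomposition $G/K=H\times_{K_H}\mathfrak q_0$ we have $d(he^YK)=|Y|$. Thus $d^2$ is smooth, and $d$ is proper modulo $H$. Put
$$\varrho=\sqrt{1+d^2}-1,\qquad U_\delta=\{d<\delta\}\subset G.$$
The function $\varrho$ is smooth, convex and $1$-Lipschitz.

**Proposition 8.** *Fix a strictly dominant integral weight $\nu$ and a number $N>0$. There is a bounded smooth function $\psi$ on $H\backslash G/K$, equal to $N\varrho$ on $U_1$, with the following property for all large $k$. If $\xi$ is an $H$-invariant, $\bar\partial$-closed, square integrable $(0,s+1)$-form with values in $\mathcal O(-\Lambda-\rho-k\nu)$, then $\xi=\bar\partial\beta$ for an $H$-invariant $\beta$ satisfying*
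$$\int_{H\backslash G}|\beta|^2e^{-k\psi}\le\int_{H\backslash G}|\xi|^2e^{-k\psi}.$$

*Proof.* Take $\psi=\psi_0(\varrho)$. Here $\psi_0$ is nondecreasing, equals $Nx$ on $[0,1]$, is eventually constant, and satisfies $\psi_0''\ge-\varepsilon_0$. Take $\varepsilon_0$ small. Then, for some $c>0$, the form $R=R_\nu+\partial\bar\partial\psi$ is at least $c$ on the horizontal space and at most $-c$ on the vertical space.

By the min-max principle, $R$ has $s$ eigenvalues $\le-c$ and $r$ eigenvalues $\ge c$. Its negative spectral projection $E$ is therefore smooth. It is constant outside a compact subset of $H\backslash G$.

Let $a_j$ be an orthonormal basis of $\mathfrak n$, acting as vector fields. Take norms and adjoints with the weight $e^{-k\psi}$. Then $a_j^*=-\bar a_j+k\,\bar a_j\psi$. On our forms, (6) gives
$$[a_j,a_l^*]=kR(\bar a_l,a_j)+(\text{a fixed linear combination of the }a_i,a_i^*)+O(1).$$

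Let $\varphi$ be a smooth $(0,s+1)$-form with compact support in $H\backslash G$, and put $S=\sum\|a_j\varphi\|^2$. Below, $\mathrm{Err}$ denotes terms bounded by $C(\|\varphi\|^2+S^{1/2}\|\varphi\|)$, with $C$ independent of $k$.

The operator $\bar\partial$ is $\sum\omega^j\wedge a_j$ plus a constant matrix, where $\omega^j$ is the dual basis. Expanding the squares gives
$$2\|\bar\partial\varphi\|^2+2\|\bar\partial^*\varphi\|^2\ \ge\ S+k\langle R\varphi,\varphi\rangle-\mathrm{Err},$$
where $R$ acts on forms as a derivation. In degree $s+1$ this action is at least $\operatorname{tr}(ER)+c$.

Integrating by parts twice and using the commutator formula gives
$$S\ \ge\ \sum\langle E_{lj}a_j\varphi,a_l\varphi\rangle\ \ge\ \sum\langle E_{lj}a_l^*\varphi,a_j^*\varphi\rangle-k\langle\operatorname{tr}(ER)\varphi,\varphi\rangle-\mathrm{Err}.$$
The first sum on the right is nonnegative. Apply this bound to $(1-\varepsilon)S$, and use $\varepsilon S$ to absorb the errors. If $\varepsilon\sup|\operatorname{tr}(ER)|\le c/2$, we obtain
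$$2\|\bar\partial\varphi\|^2+2\|\bar\partial^*\varphi\|^2\ge(ck/2-C)\|\varphi\|^2\ge2\|\varphi\|^2$$
for large $k$.

Cutoffs in $\varrho$ and Friedrichs mollification extend this inequality to the common domain of $\bar\partial$ and $\bar\partial^*$. The usual Hilbert space duality argument [Hö, §1.1] produces $\beta$. ∎

## 6. The period form is nondegenerate

**Theorem 9.** *Assume* (T). *Then $P$ is positive definite on $\Pi/\mathfrak h\Pi$.*

*Proof.* Suppose a nonzero class is null for $P$. Represent it by $u\in(F_{n_0}\Pi)^{K_H}$ with $n_0$ minimal. By Proposition 6 and the smoothness of $Z^{ss}$, there is $z\in Z^{ss}$ with $(\operatorname{gr}_{n_0}u)(z)\ne0$. Choose $a,\nu,m$ for this $z$ by Lemma 5.

Let $\Pi_k=H^r_Q(\mathcal B,\mathcal O(\lambda+k\nu))$, the discrete series with parameter $\Lambda+k\nu$. Let $v_k\in F_0\Pi_k$ be the highest weight section with value $1$ at the base point. Then $v_k=f_0^kv_0$ for a highest weight section $f_0$ of $\mathcal O(\nu)$.

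Throughout the proof $k\ge1$. The constants $C,c,\delta>0$ are independent of $k$, and of the number $N$ chosen in Step 5.

### Step 1. Translating the null vector

Write $a=\sum_if_i\otimes X_i^m$ with $X_i\in\mathfrak g$. Symmetrization is equivariant, so
$$A=\sum_if_iX_i^m:\ \Pi_k\longrightarrow\Pi_{k+1}$$
commutes with $\mathfrak h$ and $K_H$. Put $u_k=A^ku$ and $n_k=n_0+mk$. Then $u_k\in(F_{n_k}\Pi_k)^{K_H}$, and
$$(\operatorname{gr}_{n_k}u_k)(z)=a(z)^k(\operatorname{gr}_{n_0}u)(z).\tag{7}$$

For $v'\in\Pi_{k+1}$, the linear form $\langle A\,\cdot,v'\rangle$ is $K$-finite. So it equals $\langle\cdot,v''\rangle$ for some $v''\in\Pi_k$. The analytic functions $\langle hAv,v'\rangle$ and $\langle hv,v''\rangle$ on $H$ have the same Taylor series at $1$, and therefore agree. Hence $P(Av,v')=P(v,v'')$. It follows that every $u_k$ is null for $P$.

### Step 2. Invariant functionals with exponential bounds

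We construct $\mathfrak h$-invariant linear forms $\ell_k$ on $\Pi_k$ with two properties.

(i) $|\ell_k(u_k)|\ge c^kk^{mk}$.

(ii) For every $v\in\Pi_k$, the series $\ell_k(e^Yv):=\sum_j\ell_k(Y^jv)/j!$ converges for $Y\in\mathfrak g$ with $|Y|<\delta$. If $v\in K v_k$, its sum is bounded by $C^k$.

The idea is to average a microlocal evaluation at $z$ over $H$ by formal stationary phase.

*Definition.* Use the coordinates of Section 2, centred at the point of $Q$ below $z$. By Lemma 4, $\mu$ has a holomorphic local section $t\mapsto(y(t),\zeta(t))$ through $z$, for $t\in\mathfrak s^*$ near $0$. For $X\in\mathfrak s$ and an indeterminate $\hbar$, consider the formal series
$$E_v(t,X)=\sum_j\frac1{j!}\,\widehat{X^jv}\big(y(t),\zeta(t)/\hbar\big).$$
It is the Taylor series of $\oint e^{\zeta(t)\cdot w/\hbar}(e^Xv)(y(t),w)\,dw$.

Put $(y',w')=e^{-X}\cdot(y(t),w)$, and use $w'$ as the variable of integration. This gives
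$$e^{-t(X)/\hbar}E_v=\oint e^{\Psi/\hbar}\,v(y',w')\,J_0J_1^k\,dw',\qquad \Psi=\zeta(t)\cdot w-t(X).\tag{8}$$
The factors $J_0,J_1$ come from the Jacobian and from the action on the two line bundles. The functions $y',\Psi,J_0,J_1$ are holomorphic in $(t,X,w')$ near $0$, and do not depend on $k$ or $v$.

Since $\mu(y(t),\zeta(t))=t$, we have
$$\Psi=O(|w'|+|X|^2).\tag{9}$$
Consequently, for $v\in F_n\Pi_k$, the coefficient of a monomial $X^\alpha$ in (8) has a pole in $\hbar$ of order at most $n+|\alpha|/2$.

For any series $b(t,X)$ with such a bound on its poles, the sum
$$\mathcal S(b)=\sum_{j\ge0}\frac{(-\hbar)^j}{j!}(\partial_t\cdot\partial_X)^jb\,\Big|_{t=X=0}$$
converges in $\mathbb C((\hbar))$. Commuting $t_i$ through $\exp(-\hbar\,\partial_t\cdot\partial_X)$ gives
$$\mathcal S\big((\partial_{X_i}+t_i/\hbar)b\big)=0.\tag{10}$$

Write Haar measure on $H$ as $J(X)\,dX\,dl$, where $h=e^Xl$, $l\in K_H$ and $J(0)=1$. Let $I(v)$ be $n_k!$ times the coefficient of $\hbar^{-n_k}$ in $\mathcal S(Je^{-t(X)/\hbar}E_v)$. Define
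$$\ell_k(v)=\int_{K_H}I(lv)\,dl .$$

*Invariance.* Regard $E_{lv}(t,X)$ as a function of $h=e^Xl$ on the formal neighbourhood of $K_H$ in $H$. Replacing $v$ by $Yv$, for $Y\in\mathfrak h$, applies the left-invariant vector field $Y$ to this function. That vector field is divergence free. Integrating over $K_H$ therefore gives
$$J\int E_{lYv}\,dl=\sum_i\partial_{X_i}\int c_i(X,l)\,E_{lv}\,dl$$
for some analytic functions $c_i$. By (10), $\ell_k(Yv)=0$.

*Proof of* (i). For $v\in F_{n_k}\Pi_k$, the $j$-th term of $\mathcal S$ has order at least $-n_k+j/2$ in $\hbar$. Only $j=0$ contributes to $I(v)$. So $\ell_k(u_k)=n_k!\,(\operatorname{gr}_{n_k}u_k)(z)$, and (7) gives (i).

*Proof of* (ii). Write $n=n_k$ and $p=\dim\mathfrak s$. Expanding the exponential in (8) gives
$$I(v)=\sum_{j\ge0}\frac{(-1)^j\,n!}{j!\,(n+j)!}\,(\partial_t\cdot\partial_X)^j\Big|_{t=X=0}\oint\Psi^{n+j}\,v(y',w')\,JJ_0J_1^k\,dw' .\tag{11}$$

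Work on the set $|t_i|\le\delta_1$, $|X_i|\le\delta_2$, $|w'_i|=\delta_2^2$. Fix $\delta_1$ small. By (9), we can then choose $\delta_2$ so small that $|\Psi|\le1$ and $p|\Psi|\le\delta_1\delta_2/2$ on this set. The points $(y',w')$ stay in a compact set $\mathcal T$ of the chart, disjoint from $\{w_1\cdots w_r=0\}$.

Cauchy's inequalities give, for holomorphic $F$,
$$|(\partial_t\cdot\partial_X)^jF(0)|\le p^j(j!)^2(\delta_1\delta_2)^{-j}\sup|F|.$$
Also $n!\,j!\le(n+j)!$. So (11) converges geometrically for *every* function $v$ holomorphic near $\mathcal T$, and
$$|I(v)|\le C^k\sup\nolimits_{\mathcal T}|v|.$$

For $|Y|$ less than a fixed $\delta\le 1$, the translate by $e^Y$ of any local representative is holomorphic near $\mathcal T$, jointly in $Y$. Hence the series in (ii) converges to $\int_{K_H}I(e^{\operatorname{Ad}(l)Y}lv)\,dl$. The representatives of $\kappa v_k=(\kappa f_0)^k\,\kappa v_0$, for $\kappa\in K$, are bounded by $C^k$ near $\mathcal T$, and so are their small translates. This proves (ii).

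### Step 3. From functionals to closed forms

For $v\in\Pi_k$, put $\phi_v(e^Y\kappa)=\ell_k(e^Y\kappa v)$, where $Y\in\mathfrak p_0$, $|Y|<\delta$ and $\kappa\in K$. Comparing Taylor series along $K$ shows that $v\mapsto\phi_v$ is a $(\mathfrak g,K)$-map for the right action. It also shows that $\phi_v$ is left invariant under $\mathfrak h$ and $K_H$. By the Mostow decomposition, $\phi_v$ defines a function on $H\backslash U_\delta$.

By (ii) and Cauchy's inequalities, each fixed Sobolev norm of $\phi_{v_k}$ on $H\backslash U_{\delta/2}$ is at most $C^k$. We use Sobolev norms that are invariant under right translation by $K$.

**Claim.** For large $k$ there is an $H$-invariant $\bar\partial$-closed $(0,s)$-form $\alpha_k$ on $U_\delta/T$, with values in $\mathcal O(-\Lambda-\rho-k\nu)$, such that
$$\|\alpha_k\|_{L^2(H\backslash U_{\delta/2})}\le C^k,\qquad (\alpha_k,v)=\frac{c_0}{\dim F_0\Pi_k}\,\ell_k(v)\quad(v\in\Pi_k).\tag{12}$$
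Here $c_0\ne0$ is independent of $k$.

Put $\Lambda_k=\Lambda+k\nu$ and $\mathfrak n_K=\mathfrak n\cap\mathfrak k$. We work in the subcomplex of $\{\phi_v\}\otimes\wedge\mathfrak n^*$ of weight $\Lambda_k+\rho$. Decompose
$$\wedge\mathfrak n^*=\bigoplus_{S\subset\Delta_n^+}\wedge\mathfrak n_K^*\wedge\omega^S,$$
where $\omega^S$ is the product of the dual root vectors and has weight $\langle S\rangle=\sum_{\beta\in S}\beta$.

Order the sets $S$ by increasing cardinality, then by decreasing height of $\langle S\rangle$, breaking ties arbitrarily. Then $\bar\partial=d_0+d_1$. Here $d_0$ is the differential of $\mathfrak n_K$ with coefficients in $\{\phi_v\}$, leaving $\omega^S$ untouched, and $d_1$ strictly increases $S$.

Consider the $K$-type of highest weight $\Lambda_k+\rho_n-\rho_c+\Sigma$, where $\Sigma$ is a sum of positive noncompact roots. By Kostant's formula [Ko], the Laplacian $\Box$ of $d_0$ acts on its $S$-component by a fixed positive multiple of
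$$|\Lambda_k+\rho_n+\Sigma|^2-|\Lambda_k+\rho_n-\langle S\rangle|^2=2\big(\Lambda_k+\rho_n,\Sigma+\langle S\rangle\big)+|\Sigma|^2-|\langle S\rangle|^2 .$$
For $S\ne\emptyset$ and large $k$ this is at least $ck-C$. So on these components $d_0$ is exact, with a homotopy $d_0^*\Box^{-1}$ of norm at most $1$ in each of our Sobolev norms.

Start with $\alpha=\phi_{v_k}\,\omega_K$, where $\omega_K$ spans $\wedge^s\mathfrak n_K^*$. The first nonzero component $\xi$ of $\bar\partial\alpha$ has $S\ne\emptyset$, and it is $d_0$-closed because $\bar\partial^2=0$. Replace $\alpha$ by $\alpha-d_0^*\Box^{-1}\xi$, and repeat. After at most $2^r$ steps we obtain a closed form $\alpha_k$. Each step loses one derivative and a factor independent of $k$. This gives the bound in (12).

The corrections vanish on the fibres $gQ$. So for $v\in F_0\Pi_k$, viewed as a function on $K$, and $g$ near $1$,
$$\int\alpha_k\wedge g\tilde v=c_0\int_K\phi_{v_k}(g\kappa)\,v(\kappa)\,d\kappa=\frac{c_0}{\dim F_0\Pi_k}\,\phi_v(g).$$
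The last equality is Schur orthogonality on $K$. Differentiate at $g=1$ and use $\Pi_k=U(\mathfrak g)F_0\Pi_k$. This proves the claim.

### Step 4. A Cauchy estimate

Let $\beta$ be any $H$-invariant $\bar\partial$-closed $(0,s)$-form on $U_{\delta/8}/T$, with values in the same bundle. We show that
$$|(\beta,u_k)|\le C^kk^{mk}\,\|\beta\|_{L^2(H\backslash U_{\delta/8})}.\tag{13}$$

Fix a representative $\tilde u$ with compact support in $U_{\delta/8}/T$. Expanding $A^k$ writes $(\beta,u_k)$ as a sum of at most $C^k$ terms of the form
$$\partial_{t_1}^m\cdots\partial_{t_k}^m\Big|_{t=0}\int\beta\wedge f_{i_k}e^{t_kX_{i_k}}\cdots f_{i_1}e^{t_1X_{i_1}}\tilde u .$$
For $|t_j|\le c/k$, all partial products of the exponentials stay in a fixed small neighbourhood of the identity. On this polydisc the integral is holomorphic in $t$, by Section 2, and is bounded by $C^k\|\beta\|$. Cauchy's inequalities give (13).

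### Step 5. Globalization

Let $\chi$ be a smooth function of $d$, equal to $1$ on $U_{\delta/4}$ and supported in $U_{\delta/2}$. Fix $N>0$. For large $k$, Proposition 8 solves
$$\bar\partial\beta_k=\bar\partial\chi\wedge\alpha_k .$$
The right side is supported where $\delta/4\le d\le\delta/2$. There $\psi$ exceeds its supremum on $U_{\delta/8}$ by at least $2cN$. So (12) gives
$$\|\beta_k\|_{L^2(H\backslash U_{\delta/8})}\le C^ke^{-cNk}.\tag{14}$$

The form $\alpha'=\chi\alpha_k-\beta_k$ is closed on all of $D$. Since $\psi$ is bounded, it lies in the *unweighted* space $L^2(H\backslash G)$. Put
$$(\tau v)(g)=\int_D\alpha'\wedge g\tilde v .$$
This is a right convolution of $\alpha'$ with a smooth compactly supported kernel, so it is smooth and square integrable on $H\backslash G$. It depends only on $v$, and $\tau$ is a $(\mathfrak g,K)$-map.

By Step 1 and (5), $(\alpha',u_k)=\ell_\tau(u_k)=0$. Thus $(\alpha_k,u_k)=(\beta_k,u_k)$. The dimension of $F_0\Pi_k$ is polynomial in $k$. Combining (i), (12), (13) and (14), we get
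$$c^kk^{mk}\le C^kk^{mk}e^{-cNk}$$
for all sufficiently large $k$. The threshold for $k$ depends on $N$, but $c$ and $C$ do not. For large $N$ this is a contradiction. ∎

## 7. The real reduced space

We now prove Theorem 2(a), by deforming the symplectic form and rescaling towards $Q$.

### A Moser flow

Let $\eta\in\mathfrak t_0$ correspond to $-i\Lambda$, and identify $D$ with $\Omega_\pi$ by $x=gT\mapsto\eta_x=\operatorname{Ad}(g)\eta$. Put $f=d^2/2$. For $t\ge0$ define a one-form on $G$ by
$$\vartheta_t=B(\eta,g^{-1}dg)+t\beta,\qquad \beta=\tfrac i2(\bar\partial f-\partial f).$$
Then $d\vartheta_t=iR^t$ on $D$, where $R^t=R_\Lambda+t\,\partial\bar\partial f$. The form $-d\vartheta_0$ is the Kirillov–Kostant form.

By Section 5, $R^t$ is at least $c$ on the horizontal space and at most $-c$ on the vertical space. So its eigenvalues have modulus at least $c$, and $d\vartheta_t$ is symplectic. Contracting $\vartheta_t$ with the vector fields of $\mathfrak h_0$ gives a moment map $\Phi_t$.

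Define the Moser field $V+\bar V$, with $V$ of type $(1,0)$, by $\iota_{V+\bar V}d\vartheta_t=-\beta$. Equivalently, $R^t(V,\bar W)=-\frac12df(\bar W)$ for all $W$. On $D\times[0,\infty)$, the field $\partial_t+V+\bar V$ spans the kernel of the total differential $d\vartheta$, and it preserves $\Phi_t$. Along its trajectories,
$$\dot f=-4R^t(V,\bar V),\qquad |\dot f|\le Cf.\tag{15}$$

**Lemma 10.** *Along each trajectory, $tf$ stays bounded as $t\to\infty$.*

*Proof.* Let $\mathcal W$ be the $R^t$-orthogonal complement of the vertical space. The form $R^t$ is positive definite on $\mathcal W$. Since $df$ vanishes on vertical vectors, $V\in\mathcal W$. So $f$ is nonincreasing, and hence bounded.

Let $w$ be the $(1,0)$-part of the gradient of $f$. It is horizontal. For vertical $W$, formula (6) gives
$$\partial\bar\partial f(w,\bar W)=-B(w,[w,\bar W])=0.$$
So $w\in\mathcal W$ as well. We have $df(w)=f$.

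The Hessian of $f$ is at most $1$ along $H/K_H$, so it is at most $1+C\sqrt f$ where $f$ is bounded. Hence $R^t(w,\bar w)\le f\,(C+t+Ct\sqrt f)$. The Cauchy–Schwarz inequality in $\mathcal W$ now gives
$$\dot f\le-\frac{f}{C+t+Ct\sqrt f}.$$

This first implies $f=O(t^{-\varepsilon})$ for some $\varepsilon>0$. If $f$ is not identically zero, it then implies
$$\frac d{dt}\log(tf)\le\frac{C+Ct\sqrt f}{t^2}.$$
The right side is integrable at infinity. ∎

### The limit $t=\infty$

Let $\Sigma=\{(x,\zeta)\in\mathcal Y:\ Y:=\zeta+\bar\zeta\in\mathfrak q_0\}$. It is diffeomorphic to $Q\times\mathfrak q_0$. For $0<\epsilon\le1$, put $t=\epsilon^{-2}-1$ and embed $\Sigma$ in $D$ by $(x,\zeta)\mapsto e^{\epsilon Y}x$. Then $D=H\times_{K_H}\Sigma$.

At $g=e^{\epsilon Y}\kappa$, with $x=\kappa T$, we have
$$\vartheta=B(\eta,\kappa^{-1}d\kappa)+B\big(\eta_x+t\epsilon\operatorname{Im}\zeta,\ e^{-\epsilon Y}d\,e^{\epsilon Y}\big),$$
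$$\Phi=\mathrm{pr}\ e^{\epsilon\operatorname{ad}Y}\big(\eta_x+t\epsilon\operatorname{Im}\zeta\big).$$
The $d\epsilon$-component of $\vartheta$ vanishes, because $B(\eta_x,Y)=B(\operatorname{Im}\zeta,Y)=0$.

Expand in powers of $\epsilon$, using $\mathfrak k\perp\mathfrak p$. This shows that $\vartheta$, $\Phi|_{\mathfrak k_H}$ and $\epsilon\,\Phi|_{\mathfrak s}$ extend smoothly to $\epsilon=0$. There
$$\vartheta=B(\eta,\kappa^{-1}d\kappa)+B(\operatorname{Im}\zeta,dY),\qquad \epsilon\,\Phi|_{\mathfrak s}=B(\operatorname{Im}\zeta,\cdot)|_{\mathfrak s}.$$

Let $\mathcal X\subset\Sigma\times[0,1]$ be the zero set of $\epsilon\,\Phi|_{\mathfrak s}$. Let $\mathcal Z\subset\mathcal X$ be the closed subset where also $\Phi|_{\mathfrak k_H}=0$. We claim that near $\mathcal Z$, the map $\mathcal X\to[0,1]$ is a smooth family of Hamiltonian $K_H$-manifolds.

At $\epsilon=0$ the fibre $\mathcal X_0$ is $Z$. On it, $-d\vartheta$ is the Kähler form $\omega_Q+i\partial\bar\partial|\zeta|^2$, where $\omega_Q$ is the invariant form representing $\mathcal O(\Lambda)$. Up to sign, $\Phi|_{\mathfrak k_H}$ is the moment map of this linearization. By the Kempf–Ness theorem [KN, Sj],
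$$\mathcal Z_0\subset Z^{ss},\qquad \mathcal Z_0/K_H\cong Z^{ss}/\!/\mathbf K_H .$$
Lemma 4 shows that $\epsilon\,\Phi|_{\mathfrak s}$ is a submersion on $\Sigma$ at the points of $\mathcal Z_0$.

Now consider a point of $\mathcal Z$ with $\epsilon>0$. The vector fields of $\mathfrak s_0$ span a complement $E$ to $T\Sigma$ in $TD$. It is isotropic, because $\Phi=0$. The differential of $\Phi|_{\mathfrak s}$ on $D$ is onto, with kernel the symplectic orthogonal $E^\perp\supset E$. So it is onto on $T\Sigma$, and $T\mathcal X_\epsilon\cong E^\perp/E$ is symplectic. This proves the claim. By construction, $\mathcal Z_1/K_H=M$.

Near $\mathcal Z$, the kernel of $d\vartheta$ on $\mathcal X$ is spanned by a unique smooth vector field $\xi$ with $d\epsilon(\xi)=1$. Its local flow commutes with $K_H$ and preserves the fibrewise symplectic forms and moment maps.

At a point of $\mathcal Z$ with $\epsilon>0$, add to $\partial_t+V+\bar V$ the vector of $E$ that makes it tangent to the slice. The result annihilates $\Phi$, so it is tangent to $\mathcal X$. Its contraction with $d\vartheta$ is the differential of a component of $\Phi|_{\mathfrak s}$, which vanishes on $\mathcal X$. So it is proportional to $\xi$. Thus the trajectories of $\xi$ in $\mathcal Z$ are, modulo $H$, Moser trajectories.

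By (15) and Lemma 10, $|Y|^2=2(1+t)f$ stays bounded along them. The sets $\mathcal Z\cap\{|Y|\le C\}$ are compact, so every trajectory in $\mathcal Z$ exists for all $\epsilon\in[0,1]$.

The flow therefore identifies a neighbourhood of $\mathcal Z_1$ in $\mathcal X_1$ with a neighbourhood of $\mathcal Z_0$ in $Z^{ss}$, as Hamiltonian $K_H$-manifolds. It lifts to the principal $T$-bundle by an invariant connection. Passing to quotients proves Theorem 2(a). ∎

## 8. End of the proofs

**Theorem 2.** By Lemma 7 and Theorem 9, the map $u\mapsto\tau_u$ is a conjugate-linear injection of $\Pi/\mathfrak h\Pi$ into $\mathcal H$ with dense image. Up to a constant it is an isometry for $P$. Hence $m(\pi)=\dim\Pi/\mathfrak h\Pi$. Together with Proposition 6, this gives (c) and (d).

The quotient map $Z^{ss}\to Z^{ss}/\!/\mathbf K_H$ is affine, so $H^i(M,\mathcal L_M)=H^i(Z^{ss},\mathcal L)^{K_H}$. Proposition 6 now gives (b). The quotient is projective over an affine variety by construction, and it is normal because $Z^{ss}$ is smooth. ∎

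**Corollary 3.** The first assertion is immediate. If $M$ is compact, it is projective, so $H^0(M,\mathcal L_M)$ is finite dimensional. A noncompact component is irreducible and carries a nonconstant regular function. Multiplying a nonzero section by its powers gives infinitely many independent sections.

In the free compact case, $M$ is a projective manifold and $\mathcal L_M$ is a line bundle. The group $K_H$ acts trivially on $\det\mathfrak s$ and $\det\mathfrak k_H$, so $\mathcal K_{\mathcal Y}$ descends to the canonical bundle of $M$. By (2),
$$c_1(\mathcal L_M)+\tfrac12c_1(M)=[\omega_M/2\pi].$$
The vanishing in Theorem 2(b) and the Hirzebruch–Riemann–Roch theorem give the stated integral. ∎
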